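\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\db}{\overline\partial}
\newcommand{\cE}{\mathscr E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[An exponential spectral gap]{An exponential spectral gap for the Kodaira Laplacian on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a holomorphic line bundle with an arbitrary smooth Hermitian metric over a projective manifold of dimension $n$. We prove that, with at most $\eps k^n$ exceptions, the non-zero eigenvalues of the Kodaira Laplacian on $L^k$-valued $(0,q)$-forms exceed $e^{-C_\eps k}$. No assumption is made on the curvature, and the proof is arithmetic. The result identifies the energy scale at which Berezin--Toeplitz quantization by lower energy forms turns into quantization by harmonic forms. As an application, asymptotic cohomology is upper semicontinuous at a projective fibre of any deformation, algebraic or not. On Riemann surfaces we determine the limit distribution of the exponentially small eigenvalues.
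\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Berezin--Toeplitz quantization sends a function $f$ to the operators $PfP$, where $P$ projects onto the holomorphic sections of a high power of a positive line bundle. If the curvature is indefinite, harmonic $(0,q)$-forms are the natural substitute for holomorphic sections, but their Bergman kernel is in general not understood. Hsiao and Marinescu \cite{HM} showed that the calculus survives for any curvature if one uses instead the eigenforms of the Kodaira Laplacian with eigenvalue at most $k^{-N}$.

To return from these \emph{lower energy forms} to harmonic forms they need a further hypothesis. Either the Laplacian has a polynomial spectral gap \cite[Theorem 1.9]{HM}, or the curvature never has index $q\pm1$ \cite[Theorem 1.7]{HM}. Gaps are known mainly under positivity assumptions; see \cite{MM,HM14} and the recent papers \cite{ILMM,Ch}. This leaves a basic question: for an arbitrary Hermitian line bundle, how small are the non-zero eigenvalues? We answer it, to leading order in their number, on all projective manifolds.

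We work in the following setting.
\begin{itemize}
\item[(A)] $(M,\Theta)$ is a compact connected Hermitian manifold of dimension $n$, $(L,h)$ is a holomorphic line bundle with a smooth Hermitian metric, and $0\le q\le n$.
\end{itemize}
Let $u=\frac{\sqrt{-1}}{2\pi}R^L$. Let $M(q)$ be the set where $u$ is non-degenerate with $q$ negative eigenvalues, and put
\[
I_q(h)=\frac1{n!}\int_{M(q)}|u^n|.
\]
Let $\Box^{(q)}_k$ be the Kodaira Laplacian on $\Omega^{0,q}(M,L^k)$, and let $\cE^q_\lambda=\cE^q_\lambda(M,L^k)$ be the sum of its eigenspaces with eigenvalue at most $\lambda$. Thus $\dim\cE^q_0=h^q(M,L^k)$, and
\[
N^q_k(\lambda):=\dim\cE^q_\lambda-h^q(M,L^k)
\]
counts the eigenvalues in $(0,\lambda]$. By Demailly \cite{De85},
\begin{equation}\label{weyl}
\dim\cE^q_1=I_q(h)k^n+o(k^n),
\end{equation}
and the same holds for the cutoff $k^{-N}$, $N$ large \cite{HM14}. The difference $I_q(h)k^n-h^q(M,L^k)$, the defect in the holomorphic Morse inequalities, is often of order $k^n$. It therefore consists of eigenvalues that lie below every power of $k$.

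Our main result bounds these eigenvalues from below.

\begin{thm}\label{main}
Assume \textup{(A)} and let $M$ be projective. For every $\eps>0$ there is $t>0$ such that
\[
N^q_k(e^{-tk})\le\eps k^n\qquad\text{for all large }k.
\]
If $M$ and $L$ are defined over $\overline\Q$, then the eigenvalues $\lambda$ of $\Box^{(q)}_k$ satisfy
\begin{equation}\label{logdet}
\sum_{0<\lambda\le1}\log\frac1\lambda\le Ck^{n+1},
\end{equation}
so that $N^q_k(e^{-tk})\le Ck^n/t$ for all $t>0$.
\end{thm}

Exceptional eigenvalues must be allowed. For a flat line bundle $L$ on an elliptic curve, the lowest eigenvalue is comparable to the squared distance from $L^k$ to the trivial bundle. For a Liouville choice of $L$ it is non-zero but tends to $0$ along a subsequence faster than any prescribed rate. The same example shows that \eqref{logdet} fails over $\C$.

The matching upper bound is elementary and does not need projectivity.

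\begin{prop}\label{sub}
Assume \textup{(A)}. For every $\eps>0$ there is $c>0$ such that $\dim\cE^q_{e^{-ck}}\ge(I_q(h)-\eps)k^n$ for all large $k$.
\end{prop}

So on a projective manifold the defect in the Morse inequalities consists, up to $\eps k^n$, of eigenvalues between $e^{-tk}$ and $e^{-ck}$.

Let $P_\lambda$ be the orthogonal projection onto $\cE^q_\lambda$, and let $T^{(q),f}_{k,\lambda}=P_\lambda fP_\lambda$ be the Toeplitz operator of \cite{HM}. We write $\norm\cdot_1$ for the trace norm. The two quantizations sit at the two ends of the exponential scale.

\begin{cor}\label{toep}
Assume \textup{(A)}. Let $f$ be bounded and measurable, and let $\lambda_k=e^{-t_kk}$ with $t_k>0$.
\begin{itemize}
\item[(i)] If $t_k\to0$, then $\norm{T^{(q),f}_{k,\lambda_k}-T^{(q),f}_{k,k^{-N}}}_1=o(k^n)$ for every $N>0$.
\item[(ii)] If $t_k\to\infty$ and $M$ is projective, then $\norm{T^{(q),f}_{k,\lambda_k}-T^{(q),f}_{k,0}}_1=o(k^n)$.
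\end{itemize}
\end{cor}

Theorem \ref{main} has a consequence in which no metric appears. Grauert's semicontinuity theorem compares $h^q(M_s,L_s^k)$ with $h^q(M_0,L_0^k)$ on a neighbourhood of $s=0$ that may shrink as $k$ grows. At leading order, one neighbourhood serves for all large $k$.

\begin{thm}\label{def}
Let $\pi:\mathcal M\to S$ be a proper holomorphic submersion with connected fibres of dimension $n$, and let $\mathcal L$ be a holomorphic line bundle on $\mathcal M$. Suppose that the fibre $M_0$ over $0\in S$ is projective. For every $\eps>0$ there is a neighbourhood $S'$ of $0$ such that, for each $s\in S'$,
\[
h^q(M_s,L_s^k)\le h^q(M_0,L_0^k)+\eps k^n\qquad\text{for all large }k.
\]
\end{thm}

In particular, the asymptotic cohomology $\widehat h^q=\limsup n!\,k^{-n}h^q(L^k)$ of \cite{Ku,De11} is upper semicontinuous at $0$. The nearby fibres need not be projective or Moishezon, so algebraic methods do not apply to them.

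We turn to the distribution of eigenvalues inside the exponential range. For $t>0$ put
\[
I_q(h,t)=\inf\big\{I_q(he^{-\psi}):\ \psi\in\mathscr C^\infty(M,\mathbb R),\ \osc\psi\le t\big\},\qquad\osc\psi=\max\psi-\min\psi .
\]

\begin{thm}\label{curve}
Assume \textup{(A)}. For every $t>0$,
\[
\limsup_{k\to\infty}k^{-n}\dim\cE^q_{e^{-tk}}\le I_q(h,t).
\]
If $n=1$, the limit exists and equals $I_q(h,t)$, which is a convex function of $t$.
\end{thm}

We now place these results. For ample $L$, Theorem \ref{main} follows at once by comparing $h$ with a positively curved metric. In that case Berman and Boucksom \cite{BB} found the asymptotics of the analytic torsion, an alternating combination of determinants, extending Bismut and Vasserot \cite{BV}. For general $L$ no such comparison metric is available. Whether some metric nearly closes the defect is a question of Demailly \cite{De11}, who settled it for $q=0$ and for surfaces.

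Small eigenvalues for semipositive bundles were studied by Donnelly \cite{Do}, and exponentially small eigenvalues of Toeplitz operators by Finski \cite{Fi}. In dimension one the Kodaira Laplacian is a Pauli operator. For sign-changing fields on planar domains, approximate zero modes are counted in \cite{El} and the ground state is estimated in \cite{HKS}.

The proof of Theorem \ref{main} replaces the Dolbeault complex by a matrix of polynomials, using the homotopy invariance of Gromov and Shubin \cite{GS}. Over $\overline\Q$ a non-zero minor of this matrix cannot be too small. This is the idea behind L\"uck's approximation theorem \cite{Lu}.

Over $\C$ a minor can be arbitrarily small. For group rings the analogous obstacle was overcome by Jaikin-Zapirain \cite{JZ}, with other methods. We show that many very small eigenvalues would force a minor to be small \emph{to high order} in the moduli of $(M,L)$. We then exclude this by a resultant argument in the style of Gelfond \cite{Ge}.

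For $n\ge2$ we do not prove that $k^{-n}\dim\cE^q_{e^{-tk}}$ converges, nor that the Bergman measures of harmonic forms converge. We also do not decide Demailly's question.

The paper is organized as follows. Section \ref{s2} contains two lemmas on small singular values. Section \ref{s3} constructs the matrices, and Section \ref{s4} proves the Diophantine estimate. Theorem \ref{main} is proved in Section \ref{s5} and Theorem \ref{def} in Section \ref{s6}. The remaining statements are proved in Section \ref{s7}.

\section{Preliminaries}\label{s2}

\noindent\textbf{Notation.}
Constants $C$ are independent of $k$ and may change from line to line. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$, so that $he^{-\psi}$ has curvature form $u+dd^c\psi$. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. A polynomial has \emph{size at most $D$} if its degree is at most $D$ and its length is at most $e^D$.

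\medskip\noindent\textbf{Counting small singular values.}
Let $d$ be a linear map of pre-Hilbert spaces, not necessarily bounded, and put $[v]=\operatorname{dist}(v,\ker d)$. Let $\nu(d,\lambda)$ be the supremum of the dimensions of the subspaces whose non-zero elements satisfy $[v]>0$ and $\norm{dv}\le\lambda[v]$. For a matrix this is the number of singular values in $(0,\lambda]$.

Write $\db^q$ for $\db$ on $\Omega^{0,q}(M,L^k)$. The Hodge decomposition and the min-max principle give
\begin{equation}\label{hodge}
N^q_k(\lambda^2)=\nu(\db^q,\lambda)+\nu(\db^{q-1},\lambda).
\end{equation}
Let primes refer to the metrics $he^{-\psi}$ and $\Theta'$. Comparing norms in \eqref{hodge} yields
\begin{equation}\label{change}
\dim\cE^q_\lambda\le\dim\cE'^q_{\lambda'},\qquad\lambda'=Ce^{k\osc\psi}\lambda,
\end{equation}
with $C=1$ if $\Theta'=\Theta$.

\begin{lem}[\cite{GS}]\label{gs}
Let $f:E\to F$ and $g:F\to E$ be maps of complexes of pre-Hilbert spaces with $gf=1+dH+Hd$. Suppose that $f$, $g$ and $H$ have norm at most $Q$. Then $\nu(d_E^q,\lambda)\le\nu(d_F^q,2Q^2\lambda)$ for $\lambda\le1/(2Q)$.
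\end{lem}

\begin{proof}
Let $\norm{dv}\le\lambda[v]$. For $z\in\ker d_F$ we have
\[
v=g(fv-z)-Hdv+(gz-dHv),
\]
and the last term is closed. Hence $[v]\le Q[fv]+Q\lambda[v]$, so $[v]\le2Q[fv]$. It follows that $\norm{dfv}\le Q\lambda[v]\le2Q^2\lambda[fv]$.
\end{proof}

\begin{lem}\label{cone}
Let $f:E\to F$ be a map of complexes whose cone is the total complex of a double complex $(d',d'')$ with at most $n+2$ rows and columns. Let $\kappa$ have the bidegree opposite to that of $d'$, and let $d'\kappa+\kappa d'=1$. Suppose that $\kappa$ and $\mathcal N=d''\kappa+\kappa d''$ have norm at most $Q$, where $Q\ge2$. Then $f$ has a homotopy inverse which, together with both homotopies, has norm at most $Q^C$, with $C=C(n)$.
\end{lem}

\begin{proof}
Put $d=d'+d''$. Then $d\kappa+\kappa d=1+\mathcal N$, so $\mathcal N$ commutes with $d$. For reasons of bidegree, $\mathcal N^{n+2}=0$. Hence $\kappa(1+\mathcal N)^{-1}$ is a contraction of the cone, of norm at most $Q^C$. Its blocks with respect to $E[1]\oplus F$ give, up to sign, the homotopy inverse and the homotopies.
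\end{proof}

\section{The Dolbeault complex as a matrix of polynomials}\label{s3}

In this section and in Section \ref{s5}, $M$ is projective. Choose a Hermitian line bundle $A$ such that $A$ and $B=L\otimes A$ are both very ample and positively curved. Fix sections $x_0,\dots,x_n$ of $A$ without common zeros, and a non-zero section $y$ of $B$.

\medskip\noindent\textbf{A Koszul resolution.}
For $-1\le j\le n$ put
\[
\mathcal K^j=\Lambda^{j+1}\C^{n+1}\otimes(A^j\otimes B)^k,
\]
so that $\mathcal K^{-1}=L^k$. Exterior multiplication $\delta$ by $(x_0^k,\dots,x_n^k)$ makes $\mathcal K^\bullet$ an exact complex. Let $\mathcal C$ be the complex of the spaces $H^0(M,\mathcal K^j)$, $0\le j\le n$, with their $L^2$ norms.

\begin{prop}\label{koszul}
For large $k$ and $\lambda\le e^{-Ck}$ we have $\nu(\db^q,\lambda)\le\nu(\delta|_{\mathcal C^q},e^{Ck}\lambda)$.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the total complex of the spaces $\Omega^{0,i}(M,\mathcal K^j)$ with $j\ge0$. There are natural maps
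\[
\Omega^{0,\bullet}(M,L^k)\longrightarrow\mathcal T\longleftarrow\mathcal C
\]
of norm at most $e^{Ck}$. We check that Lemma \ref{cone} applies to both with $Q=e^{Ck}$. The claim then follows by using Lemma \ref{gs} twice.

The cone of the first map is obtained by adding the column $j=-1$. Take $d'=\delta$, and let $\kappa$ be interior multiplication by the vector with entries $\overline{x_i^k}/\sum_l|x_l|^{2k}$. Then $\mathcal N=\pm[\db,\kappa]$ is an operator of order zero. Both $\kappa$ and $\mathcal N$ are pointwise bounded by $e^{Ck}$.

The cone of the second map is obtained by adding the row $\mathcal C$. Take $d'=\pm\db$, extended by the inclusion of $\mathcal C$. The bundles $A^j\otimes B$ with $j\ge0$ are positive. So for large $k$ their Laplacians in positive degree are bounded below by $1$ \cite[Theorem 1.5.5]{MM}. Up to sign, let $\kappa$ be the Bergman projection in degree $0$ and $\db^*\Box^{-1}$ in positive degree. Then $\norm\kappa\le1$, and $\norm{\mathcal N}\le2\norm\delta\le e^{Ck}$.
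\end{proof}

\noindent\textbf{Standard monomials.}
Let $R=\bigoplus_{a,b\ge0}R_{a,b}$, where $R_{a,b}=H^0(M,A^a\otimes B^b)$. By Skoda's division theorem \cite{Sk}, there are constants $c_0$ and $C$ with the following property. If $a+b>c_0$, every $s\in R_{a,b}$ can be written as $\sum g_is_i$ with $\norm{s_i}\le C\norm s$. Here the $g_i$ form a fixed basis of $R_{1,0}$ if $a>0$, and of $R_{0,1}$ if $a=0$.

Let $X_1,\dots,X_N$ be a union of bases of the spaces $R_{a,b}$ with $0<a+b\le c_0$, containing $x_0,\dots,x_n$ and $y$. Iterating the division, we see that
\begin{equation}\label{lift}
\text{each $s\in R_{a,b}$ is a polynomial in $X$ of length at most $e^{C(a+b+1)}\norm s$.}
\end{equation}
Fix a reduced Gr\"obner basis of the ideal of relations among the $X_i$. Its elements are bihomogeneous, and the standard monomials form a basis of $R$. Let $\K\subset\C$ be the field generated by the coefficients of the Gr\"obner basis, and let $R_\K\subset R$ be the $\K$-span of the standard monomials. Let $\gamma=(\gamma_1,\dots,\gamma_p)$ be any tuple in $\K$ that contains these coefficients.

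\begin{lem}\label{nf}
\textup{(a)} The coordinates in the standard basis of a monomial of degree at most $k$ have the form $P(\gamma)$, where $P$ is an integer polynomial of size at most $Ck$.

\textup{(b)} On $R_{a,b}$, the $L^2$ norm and the Euclidean norm of the coordinates differ by a factor at most $e^{C(a+b+1)}$.

\textup{(c)} If $\Delta\in R$ is non-zero and bihomogeneous, then $\norm{\Delta^ls}\ge e^{-C(a+b+l+1)}\norm s$ for $s\in R_{a,b}$ and $l\ge0$.
\end{lem}

\begin{proof}
(a) There are positive integer weights on the $X_i$ for which the leading monomial of each element of the Gr\"obner basis is strictly heavier than its other monomials \cite[Proposition 1.11]{St}. Reduce all non-standard monomials simultaneously, treating the $\gamma_i$ as variables. Each round lowers the largest weight of a non-standard monomial. It multiplies the total length by at most $C$ and raises the degree in $\gamma$ by at most one. The process stops after at most $Ck$ rounds.

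(b) One inequality is obvious. The other follows from \eqref{lift} and (a).

(c) The functions $(a+b)^{-1}\log|s|^2$ are quasi-plurisubharmonic, with a uniform lower bound on $dd^c$. So their supremum over $M$ exceeds their supremum over a fixed ball by at most $C$. Take a ball on whose closure $\Delta$ does not vanish. The sub-mean value inequality converts the resulting estimate for sup norms into one for $L^2$ norms.
\end{proof}

From now on we identify elements of $R$ with their coordinate vectors, and we use Euclidean norms.

\medskip\noindent\textbf{Derivations.}
Let $\tau^0=(\tau^0_1,\dots,\tau^0_m)\in\C^m$ be a transcendence basis of $\K$ over $\Q$. Let $\partial_1,\dots,\partial_m$ be the corresponding derivations of $\K$. No non-zero rational polynomial vanishes at $\tau^0$. Hence every $a\in\K$ is the value at $\tau^0$ of a unique holomorphic germ $a(\tau)$ that is algebraic over $\Q(\tau)$. The map $a\mapsto a(\tau)$ is a ring homomorphism, and it turns $\partial_i$ into $\partial/\partial\tau_i$.

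The fraction field of $R_\K$ is a finite extension of the purely transcendental field $\Q(\tau^0,x_0,\dots,x_n,y)$. So the $\partial_i$ extend uniquely to commuting derivations $\theta_i$ of this field with
\begin{equation}\label{kill}
\theta_ix_0=\dots=\theta_ix_n=\theta_iy=0 .
\end{equation}
By uniqueness, the $\theta_i$ commute with the action of $(\Q^*)^2$ that defines the bigrading. Hence they preserve bidegrees, and there is a non-zero bihomogeneous $\Delta\in R_\K$ with $\Delta\theta_iX_j\in R_\K$ for all $i$ and $j$.

We now fix $\gamma$. We require that $\Z[\gamma]$ be stable under the $\partial_i$ and contain the coefficients of $\Delta$ and of all $\Delta\theta_iX_j$. This is possible: if $\K=\Q(\tau^0,\xi)$, a ring $\Z[\tau^0,\xi,1/w]$ with suitable $w\in\Z[\tau^0]$ has these properties. Fix a closed polydisc $U$ centred at $\tau^0$ near which all the $\gamma_i(\tau)$ are holomorphic.

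\begin{lem}\label{der}
Let $X^\alpha$ be a monomial of degree at most $Ck$, and let $|\beta|\le l\le k$. Then $\Delta^{2l}\theta^\beta X^\alpha/\beta!$ lies in $R_\K$. Its coordinates, viewed as germs, are holomorphic on $U$ and bounded there by $e^{C'k}$.
\end{lem}

\begin{proof}
Put $Z=1/\Delta$. Each $\theta_i$ sends $X_j$, $Z$ and $\gamma_j$ to fixed integer polynomials in $(X,Z,\gamma)$. So it lifts to a derivation of the polynomial ring in these variables. The lift raises the degree in $Z$ by at most $2$ and the total degree by at most $C$. On polynomials of degree $O(k)$ it multiplies the length by $O(k)$.

Hence $\theta^\beta X^\alpha/\beta!$ is a polynomial in $(X,Z,\gamma)$ of degree $O(k)$, and of degree at most $2l$ in $Z$. Its length is at most $\prod_i(Ck)^{\beta_i}/\beta_i!\le e^{Cmk}$. Multiplying by $\Delta^{2l}$ removes $Z$. Now apply Lemma \ref{nf}(a).
\end{proof}

\section{Integer polynomials near a transcendental point}\label{s4}

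Let $\tau^0\in\C^m$ have algebraically independent coordinates. For $f$ holomorphic near $\tau^0$, let $\mm_\rho(f)$ be the mean of $\log|f|$ over the torus $\{|\tau_i-\tau^0_i|=\rho\text{ for all }i\}$. If $m=0$, it is just $\log|f|$. We have
\[
\mm_\rho(fg)=\mm_\rho(f)+\mm_\rho(g),\qquad\mm_\rho(f)\ge\log|f(\tau^0)|.
\]
We use two standard consequences of Mahler's inequalities \cite[\S1.6]{BG}.
\begin{itemize}
\item For a polynomial $f$ of degree at most $D$, the logarithm of its supremum over the polydisc of radius $\rho$ is at most $\mm_\rho(f)+CD$.
\item If an integer polynomial has size at most $D$, its factors have size at most $CD$. A non-constant factor of multiplicity $\mu$ has size at most $CD/\mu$.
\end{itemize}

Let $D_k\ge1$. We call a sequence $f_k$ \emph{flat on the scale $D_k$} if there are $\eta>0$ and $\rho_k\to0$ such that
\[
\mm_{\rho_k}(f_k)\le\eta D_k\log\rho_k .
\]

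\begin{prop}\label{roth}
No sequence of non-zero polynomials $P_k\in\Z[\tau]$ of size at most $D_k$ is flat on the scale $D_k$.
\end{prop}

\begin{proof}
We argue by induction on $m$. For $m=0$ the statement says that a non-zero integer has modulus at least $1$.

Let $m\ge1$, and suppose that $P_k$ is flat, with $\eta\le1$. There are finitely many integer polynomials of bounded size, and no non-zero one vanishes at $\tau^0$. So $D_k\to\infty$. We may take $D_k$ to be an integer. We drop the index $k$, write $\tau=(\tau',x)$ and $\tau^0=(\tau'^0,x^0)$, and put $j=\lfloor\eta D/8\rfloor$.

\emph{Step 1: removing factors.} Write $P=P_1P_2F$. Here $P_1\in\Z[\tau']$ is the content of $P$ as a polynomial in $x$. The factor $P_2$ collects the other irreducible factors that have multiplicity greater than $j$.

The induction hypothesis, applied to subsequences, gives $\mm_\rho(P_1)\ge\frac14\eta D\log\rho$ for large $k$. The irreducible factors of $P_2$ have size at most $C/\eta$. They therefore lie in a finite set, so $\mm_\rho(P_2)\ge\log|P_2(\tau^0)|\ge-CD$. Hence, for large $k$, we have $|F|\le\rho^{\eta D/2}$ on the polydisc of radius $\rho$.

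Write $F=\sum_{i\le d}F_i(\tau')(x-x^0)^i$, where $d=\deg_xF$. Cauchy's inequalities give
\begin{equation}\label{smallF}
|F_i(\tau')|\le\rho^{\eta D/4}\qquad\text{for }i\le2j,\quad|\tau'-\tau'^0|\le\rho .
\end{equation}
The leading coefficient $F_d$ is a non-zero element of $\Z[\tau']$ of size at most $CD$. By \eqref{smallF} and the induction hypothesis, $d>j$ for large $k$.

\emph{Step 2: a resultant.} Put
\[
G=\sum_{l=1}^jc_l\,\frac{\partial_x^lF}{l!}\in\Z[\tau],\qquad c_l\in\{0,\dots,D\}.
\]
An irreducible factor of $F$ involves $x$ and has multiplicity $\mu\le j$, so it does not divide $\partial_x^\mu F$. Hence the vectors $c$ for which it divides $G$ lie in a hyperplane. There are at most $D$ such hyperplanes, and they cannot cover $\{0,\dots,D\}^j$. Choose $c$ so that $G$ is coprime to $F$.

Consider the map $(V,W)\mapsto VF+WG$ from pairs of polynomials of degree less than $d$ in $x$ to polynomials of degree less than $2d$. Its determinant $S$ is a non-zero element of $\Z[\tau']$ of size at most $CD^2$.

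Compute $S$ in the bases $(x-x^0)^i$, at a point with $|\tau'-\tau'^0|\le\rho$. All entries are at most $e^{CD}$. The coefficient of $(x-x^0)^i$ in $G$ is $\sum_lc_l\binom{i+l}{l}F_{i+l}$. So by \eqref{smallF}, the entries in the rows $i=0,\dots,j$ are at most $e^{CD}\rho^{\eta D/4}$. Hadamard's inequality gives
\[
|S(\tau')|\le e^{CD^2}\rho^{(j+1)\eta D/4}\le e^{CD^2}\rho^{\eta^2D^2/32}.
\]
Thus $S$ is flat on the scale $CD^2$. This contradicts the induction hypothesis.
\end{proof}

\begin{cor}\label{rothK}
Let $\K$, $\gamma$ and $\tau^0$ be as in Section \ref{s3}. Let $P_k$ be integer polynomials of size at most $D_k$ with $P_k(\gamma)\ne0$. Then $P_k(\gamma(\tau))$ is not flat on the scale $D_k$. If $\K$ is a number field, then $|P_k(\gamma)|\ge e^{-CD_k}$.
\end{cor}

\begin{proof}
We may take $D=D_k$ to be an integer. Choose a non-zero $w\in\Z[\tau]$ such that all $w\gamma_i$ are integral over $\Z[\tau]$. The norm $\widetilde P$ of $w^DP(\gamma)$ from $\K$ to $\Q(\tau)$ is a non-zero element of $\Z[\tau]$.

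The conjugates of the $w\gamma_i$ are roots of fixed monic polynomials over $\Z[\tau]$. Hence $|\widetilde P(\tau)|\le e^{CD}(1+|\tau|)^{CD}$ on $\C^m$, and $\widetilde P$ has size at most $CD$.

The same bound for the other conjugates gives $|\widetilde P|\le e^{CD}|P(\gamma(\tau))|$ near $\tau^0$. Both assertions follow, the first by Proposition \ref{roth} and the second because $|\widetilde P|\ge1$ when $m=0$.
\end{proof}

\section{Proof of the exponential gap}\label{s5}

Fix $0\le q\le n-1$, and let $(a_0,b_0)$ be the bidegree of $\Delta$. For $0\le l\le k$, let $\sD_l$ be the matrix, in the standard bases, of
\[
\delta:\ \Lambda^{q+1}\C^{n+1}\otimes R_{qk+2la_0,\,k+2lb_0}\longrightarrow\Lambda^{q+2}\C^{n+1}\otimes R_{(q+1)k+2la_0,\,k+2lb_0}.
\]
Thus $\sD_0$ represents $\delta$ on $\mathcal C^q$. By Lemma \ref{nf}(a), the entries of $\sD_l$ are integer polynomials in $\gamma$ of size $O(k)$. In particular $\sD_l$ extends to a holomorphic matrix $\sD_l(\tau)$ on $U$, of norm at most $e^{Ck}$.

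Let $c_l$ be the number of columns of $\sD_l$, and let $r_l$ be its rank. For large $b$, the dimension of $R_{a,b}$ is a polynomial of degree $n$ in $(a,b)$, by Kodaira vanishing and Riemann--Roch. Multiplication by $\Delta^{2l}$ is injective and commutes with $\delta$. Hence
\begin{equation}\label{ranks}
c_0\le Ck^n,\qquad c_l\le c_0+Clk^{n-1},\qquad r_l\ge r_0 .
\end{equation}
It follows that every minor of $\sD_l$ is an integer polynomial in $\gamma$ of size at most $Ck^{n+1}$. Proposition \ref{koszul} and Lemma \ref{nf}(b) give
\begin{equation}\label{compare}
\nu(\db^q,\lambda)\le\nu(\sD_0,e^{Ck}\lambda)\qquad\text{for }\lambda\le e^{-Ck}.
\end{equation}

The next lemma transports approximate solutions of $\sD_0v=0$ to nearby values of the parameters.

\begin{lem}\label{transport}
There is a holomorphic $c_l\times c_0$ matrix $\Phi(\tau)$ on $U$, of norm at most $e^{Ck}$, such that $\norm{\Phi(\tau^0)v}\ge e^{-Ck}\norm v$ and
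\[
\norm{\sD_l(\tau)\Phi(\tau)v}\le e^{Ck}\big(\norm{\sD_0v}+|\tau-\tau^0|^{l+1}\norm v\big)
\]
for all $v$ and all $\tau$ in a fixed neighbourhood of $\tau^0$.
\end{lem}

\begin{proof}
For $|\beta|\le l$, consider the operator $\Delta^{2l}\theta^\beta/\beta!$. Let $E_\beta$ be the matrix whose columns are its values on the standard basis of $\mathcal C^q$. Define $E'_\beta$ in the same way for $\mathcal C^{q+1}$. By Lemma \ref{der}, these matrices are holomorphic on $U$ and have norm at most $e^{Ck}$.

By \eqref{kill}, the operator commutes with $\delta$. Apply this to the standard basis and use the Leibniz rule. We get
\begin{equation}\label{leib}
\sD_lE_\beta=\sum_{\beta'+\beta''=\beta}E'_{\beta'}\,\frac{\partial^{\beta''}\sD_0}{\beta''!}.
\end{equation}
This is an identity over $\K$, and hence an identity of holomorphic matrices on $U$.

Put $\zeta=\tau^0-\tau$ and $\Phi(\tau)=\sum_{|\beta|\le l}\zeta^\beta E_\beta(\tau)$. By \eqref{leib},
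\[
\sD_l(\tau)\Phi(\tau)=\sum_{|\beta'|\le l}\zeta^{\beta'}E'_{\beta'}(\tau)\sum_{|\beta''|\le l-|\beta'|}\frac{\zeta^{\beta''}}{\beta''!}\,\partial^{\beta''}\sD_0(\tau).
\]
The inner sum is a Taylor polynomial of $\sD_0$ at $\tau$, evaluated at $\tau^0$. By Cauchy's estimates it equals $\sD_0(\tau^0)+O(e^{Ck}|\zeta|^{l-|\beta'|+1})$. This proves the second inequality.

Finally, $\Phi(\tau^0)$ is multiplication by $\Delta^{2l}$. So the first inequality follows from Lemma \ref{nf}(b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the first assertion fails. By \eqref{hodge} and \eqref{compare}, there are a degree $q$, a number $\eps>0$, a sequence of integers $k\to\infty$ and numbers $t_k\to\infty$ such that $\nu(\sD_0,e^{-t_kk})\ge\eps k^n$.

Let $V$ be the sum of $\ker\sD_0$ and the span of the corresponding singular vectors, and let $s=\dim V$. Then $s\ge c_0-r_0+\eps k^n$, and $\norm{\sD_0v}\le e^{-t_kk}\norm v$ on $V$.

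Put $l=\lfloor\eta k\rfloor$. By \eqref{ranks} we can fix $\eta\in(0,1)$ so small that
\begin{equation}\label{excess}
s-(c_l-r_l)\ge\eps k^n/2 .
\end{equation}
Put $\rho=e^{-t_k/\eta}$, which tends to $0$. For $v\in V$, Lemma \ref{transport} gives
\begin{equation}\label{smallcol}
\norm{\sD_l(\tau)\Phi(\tau)v}\le e^{Ck}\rho^{\eta k}\norm v\qquad\text{on the polydisc of radius }\rho .
\end{equation}

Let $P(\gamma)$ be a non-zero minor of $\sD_l$ of order $r_l$. We form two square matrices of order $c_l$.
\begin{itemize}
\item The first $r_l$ rows of $\mathsf A(\tau)$ are the rows of $\sD_l(\tau)$ used in the minor. Its other rows are the coordinate vectors of the columns not used in the minor. Thus $\det\mathsf A(\tau)=\pm P(\gamma(\tau))$.
\item The first $s$ columns of $\mathsf G(\tau)$ are $\Phi(\tau)v_1,\dots,\Phi(\tau)v_s$, where the $v_i$ are an orthonormal basis of $V$. Its other columns are a fixed orthonormal basis of $(\Phi(\tau^0)V)^\perp$. Thus $|\det\mathsf G(\tau^0)|\ge e^{-Ck^{n+1}}$.
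\end{itemize}

On the polydisc of radius $\rho$, all entries of $\mathsf{AG}$ are at most $e^{Ck}$. By \eqref{smallcol}, those in the first $r_l$ rows and the first $s$ columns are at most $e^{Ck}\rho^{\eta k}$. Every term in the expansion of $\det(\mathsf{AG})$ contains at least $s-(c_l-r_l)$ entries of this kind. There are $c_l!\le e^{Ck^{n+1}}$ terms. So \eqref{excess} gives
\[
\mm_\rho\big(P(\gamma(\tau))\big)+\mm_\rho(\det\mathsf G)\le Ck^{n+1}+\tfrac12\eps\eta\,k^{n+1}\log\rho .
\]
Moreover $\mm_\rho(\det\mathsf G)\ge\log|\det\mathsf G(\tau^0)|\ge-Ck^{n+1}$. Hence $P(\gamma(\tau))$ is flat on the scale $Ck^{n+1}$, which bounds the size of $P$. This contradicts Corollary \ref{rothK}.

Now let $M$ and $L$ be defined over $\overline\Q$. Choose $A$ and the $X_i$ over $\overline\Q$, so that $\K$ is a number field. The product of the non-zero singular values $\sigma$ of $\sD_0$ is at least the modulus of any minor of order $r_0$. By Corollary \ref{rothK} it is at least $e^{-Ck^{n+1}}$. There are $O(k^n)$ singular values, each at most $e^{Ck}$. Therefore
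\[
\int_0^\infty\nu(\sD_0,e^{-x})\,dx=\sum_{0<\sigma\le1}\log\frac1\sigma\le Ck^{n+1}.
\]
By \eqref{weyl}, $\nu(\db^q,1)=O(k^n)$. Together with \eqref{compare}, this gives $\int_0^\infty\nu(\db^q,e^{-x})\,dx\le Ck^{n+1}$. By \eqref{hodge}, this proves \eqref{logdet}.
\end{proof}

\section{Semicontinuity under deformations}\label{s6}

We use Berman's local holomorphic Morse inequalities \cite{Be}. Let $B_k$ be the measure $\sum_i|v_i|^2dv_M$, where the $v_i$ are an orthonormal basis of $\cE^q_0$. Then
\begin{equation}\label{berman}
B_k\le Ck^n\,dv_M,\qquad\limsup_{k\to\infty}k^{-n}B_k\le\frac{|u^n|}{n!}\quad\text{pointwise}.
\end{equation}
The first bound is uniform in compact families of smooth metrics.

The idea is that a small deformation of $M_0$ is trivial outside a thin neighbourhood of an ample divisor. A weight of small Monge--Amp\`ere mass hides this neighbourhood, up to an error below $e^{-tk}$.

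\begin{proof}[Proof of Theorem \ref{def}]
Fix metrics $\Theta$ on $M_0$ and $h$ on $L_0$. Let $t$ be given by Theorem \ref{main} for $\eps/2$, and put $\lambda=e^{-tk}$. Let $A$ be a very ample line bundle on $M_0$ with curvature form $\omega>0$. Let $\sigma$ be a non-zero section of $A$ with $|\sigma|\le\frac12$.

Let $\eta\in(0,1)$, to be fixed below. Choose $\varrho\in(0,\frac12)$ so that $\ell=\log\varrho^{-2}$ satisfies $\eta\ell\ge2t+3$.

\emph{Step 1: trivialization.} The manifold $M_0\setminus\{\sigma=0\}$ is Stein. By Siu's theorem \cite{Si} it has a Stein neighbourhood in $\mathcal M$ with a holomorphic retraction $r$. The map $(r,\pi)$ trivializes the family near any compact subset of $M_0\setminus\{\sigma=0\}$. By Cartan's Theorem B, the identity of $L_0$ extends to a morphism $r^*L_0\to\mathcal L$, which is an isomorphism near that subset.

Extend these trivializations smoothly. For $s$ near $0$ we may then identify $(M_s,L_s)$ smoothly with $(M_0,L_0)$. The holomorphic structures converge in $\mathscr C^\infty$ as $s\to0$, and they do not depend on $s$ on $\{|\sigma|>\varrho/3\}$. We keep the metric $h$. We choose Hermitian metrics $\Theta_s\to\Theta$ that equal $\Theta$ on this set.

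\emph{Step 2: a weight.} Put $\psi=-\log(|\sigma|^2+\varrho^2)$. Then $0\le\psi\le\ell$, and $\psi\ge\ell-1$ on $\{|\sigma|\le\varrho\}$. On $M_0$ the form $\beta=\omega-dd^c\psi$ is semipositive and cohomologous to $\omega$.

For $|a|\le\eta$, let $u_a$ be the curvature form of $he^{a\psi}$, and let $\norm\cdot_a$ be the $L^2$ norm it defines. On $M_0$ we have $\pm u_a\le C\omega+\eta\beta$. Also $\psi\le-\log|\sigma|^2$, which is integrable. Hence
\begin{equation}\label{mass}
\int\psi\,|u_a^n|\le\int\psi\,(C\omega)^n+\ell\int\big((C\omega+\eta\beta)^n-(C\omega)^n\big)\le C(1+\eta\ell)\le C_1\eta\ell ,
\end{equation}
with $C_1$ independent of $\eta$ and $\varrho$. With $C_1$ doubled, the same bound holds on $M_s$ for all $s$ in a neighbourhood $S'$ of $0$. Fix $s\in S'$.

Let $|\cdot|_a$ be the quotient norm on $H=H^q(M_s,L_s^k)$ induced by $\norm\cdot_a$. The harmonic representative minimizes the norm. So the derivative in $a$ of the logarithm of the Gram determinant of $|\cdot|_a$ equals $k\int\psi B_{k,a}$, where $B_{k,a}$ is the measure $B_k$ for $he^{a\psi}$.

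Let $e^{\mu_i}\ge1$ be the eigenvalues of $|\cdot|_\eta^2$ relative to $|\cdot|_{-\eta}^2$. By \eqref{berman}, \eqref{mass} and Fatou's lemma, $\sum\mu_i\le5C_1\eta^2\ell k^{n+1}$ for large $k$. Hence there is a subspace $H'\subset H$, of codimension at most $10C_1\eta k^n$, on which
\begin{equation}\label{persist}
|c|_{-\eta}\ge e^{-\eta\ell k/4}|c|_\eta .
\end{equation}
We fix $\eta$ so that $10C_1\eta\le\eps/2$.

\emph{Step 3: comparison with $M_0$.} It remains to show that $\dim H'\le\dim\cE^q_\lambda(M_0,L_0^k)$ for large $k$.

Let $0\le\chi\le1$ be smooth, equal to $0$ on $\{|\sigma|\le\varrho/2\}$ and to $1$ on $\{|\sigma|\ge\varrho\}$. For $c\in H'$, let $v$ be its harmonic representative for the metric $he^{\eta\psi}$. Then $\chi v$ is a form on $M_0$.

If the inequality fails, there is $c\in H'$ with $|c|_\eta=1$ and $\chi v\perp\cE^q_\lambda(M_0,L_0^k)$. Put $\epsilon_k=C_\chi e^{-\eta(\ell-1)k/2}$, where $C_\chi$ is a large constant depending on $\chi$. Then $\norm{\chi v}_0\le1$ and $\norm{\db(\chi v)}_0\le\epsilon_k$. The spectral decomposition on $M_0$ gives
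\[
\chi v=\db w+e,\qquad\norm w_0\le\lambda^{-1/2},\qquad\norm e_0\le\lambda^{-1/2}\epsilon_k .
\]
On $M_s$, the class $c$ is represented by
\[
v-\db(\chi w)=(1-\chi^2)v+\chi e-\db\chi\wedge w .
\]
The first and last terms on the right are supported in $\{|\sigma|\le\varrho\}$. Hence $|c|_{-\eta}\le3\lambda^{-1/2}\epsilon_k$.

With \eqref{persist}, this gives $\eta\ell/4\ge\eta(\ell-1)/2-t/2-O(1/k)$. This is false for large $k$, because $\eta\ell\ge2t+3$.
\end{proof}

\section{Eigenvalues inside the exponential range}\label{s7}

\begin{proof}[Proof of Proposition \ref{sub}]
Let $K\subset M(q)$ be a compact domain with smooth boundary, and let $\eta>0$ be small. Near each point of $K$ choose coordinates and a frame of $L$ with the following properties, uniformly in the point. The metric $\Theta$ is Euclidean at the origin. The frame has squared norm $e^{-\phi}$, where $\phi=\sum a_j|z_j|^2+O(|z|^3)$ and $a_j<0$ exactly for $j\le q$.

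For all small $r$, we can cover $K$ up to measure $\eta$ by finitely many disjoint polydiscs centred at the origins of such charts, with radii in $[\vartheta r,r]$. Here $\vartheta>0$ does not depend on $r$. Indeed, a maximal disjoint family of equal radii covers a fixed fraction of what is left, apart from a thin boundary layer. So a fixed number of generations suffices.

Choose metrics $he^{-\psi}$ and $\Theta'$, with $|\psi|\le Cr^3$, as follows. On a polydisc of radius $r_i$ they equal the quadratic and Euclidean models in the region $\{|z_j|^2\le(1-\eta/4)r_i^2\text{ for all }j\}$. In that region the forms
\[
\bar z_1^{\alpha_1}\cdots\bar z_q^{\alpha_q}z_{q+1}^{\alpha_{q+1}}\cdots z_n^{\alpha_n}\exp\Big(k\sum_{j\le q}a_j|z_j|^2\Big)\,d\bar z_1\wedge\dots\wedge d\bar z_q
\]
are annihilated by $\db$ and $\db^*$. Their pointwise squared norms are proportional to $\prod_j|z_j|^{2\alpha_j}e^{-k|a_j||z_j|^2}$.

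Take those with $\alpha_j\le(1-\eta)k|a_j|r_i^2$ for all $j$. For large $k$, the fraction of the squared norm of each that lies outside $\{|z_j|^2\le(1-\eta/2)r_i^2\text{ for all }j\}$ is at most $e^{-3c_1r^2k}$, where $c_1>0$ is independent of $r$. After a cutoff depending only on the $|z_j|$, the forms remain orthogonal. On their span, $\norm{\db v}^2+\norm{\db^*v}^2\le e^{-2c_1r^2k}\norm v^2$ for large $k$.

A polydisc contributes $\prod_j(1-\eta)k|a_j|r_i^2$ forms. This is $(1-\eta)^n(1+O(r))k^n$ times its $|u^n|/n!$-measure. So the total is at least $(I_q(h)-\eps)k^n$ if $K$ is large and $\eta$ and $r$ are small. Finally take $r$ so small that $\osc\psi<c_1r^2$, and apply \eqref{change}. This gives the claim with $c=c_1r^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toep}]
For $\lambda\le\mu$ and $P'=P_\mu-P_\lambda$ we have $P_\mu fP_\mu-P_\lambda fP_\lambda=P'fP_\mu+P_\lambda fP'$. The trace norm of this operator is at most $2\sup|f|\cdot\operatorname{rank}P'$. In case (i) the rank is $o(k^n)$ by Proposition \ref{sub} and \eqref{weyl}. In case (ii) it is $o(k^n)$ by Theorem \ref{main}.
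\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
The upper bound follows from \eqref{change} with $\lambda=e^{-tk}$, and from \eqref{weyl} for $he^{-\psi}$.

Let $n=1$. By Riemann--Roch it suffices to treat $q=0$. The function $\psi\mapsto\int(u+dd^c\psi)_+$ is convex, and $\osc$ is a seminorm. So $I_0(h,t)$ is convex in $t$, and hence continuous for $t>0$. It is therefore enough to prove that, for $0<7\eps<t$,
\begin{equation}\label{lower}
\liminf_{k\to\infty}k^{-1}\dim\cE^0_{e^{-(t-7\eps)k}}\ge I_0(h,t).
\end{equation}

\emph{Step 1: a double obstacle problem.} Choose a smooth non-decreasing function $g$ that vanishes on $[-t+\eps,-\eps]$ and satisfies $g(-t)\Theta\le u\le g(0)\Theta$. The constants $-t$ and $0$ are a subsolution and a supersolution of
\[
u+dd^c\psi=g(\psi)\Theta .
\]
So this equation has a smooth solution with $-t\le\psi\le0$.

Write $g(\psi)\Theta=\mu_+-\mu_-$, and let $m_\pm$ be the masses of $\mu_\pm$. Then $m_+\ge I_0(h,t)$ and $m_+-m_-=\deg L$. Moreover $\psi\ge-\eps$ on $S_+=\operatorname{supp}\mu_+$, and $\psi\le-t+\eps$ on $S_-=\operatorname{supp}\mu_-$. We may assume that both measures are non-zero, since otherwise \eqref{lower} is trivial or follows from Riemann--Roch.

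\emph{Step 2: replacing $\mu_-$ by point masses.} Take a maximal $r$-separated set $\{p_i\}$ in $S_-$. Partition $S_-$ into cells according to the nearest $p_i$, and let $b_i=O(r^2)$ be the $\mu_-$-mass of the $i$-th cell. Take disjoint coordinate discs $D_i=\{|z|<r_i\}$ centred at $p_i$, with $r_i$ comparable to $r$. Let $\mu'$ be the measure that spreads the mass $b_i$ uniformly over $\partial D_i$.

Let $v$ be the Green potential with $dd^cv=\mu_--\mu'$. The cells at distance $O(r)$ from a point contribute $O(r^2\log(1/r))$ to $v$ at that point. Any other cell contributes $O(b_ir/d)$, where $d$ is its distance from the point. Hence $v=O(r)$ uniformly.

Define
\[
\psi'=\psi+v+\sum_ib_i\mathbf 1_{D_i}\log\frac{r_i^2}{|z|^2},\qquad\text{so that}\qquad u+dd^c\psi'=\mu_+-\sum_ib_i\delta_{p_i}.
\]
Fix $r$ so small that the closed discs avoid $S_+$, that $\psi'\ge-2\eps$ on $S_+$, and that $\psi'\le-t+4\eps$ on the annuli $\{r_i/2\le|z|\le r_i\}$.

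\emph{Step 3: quasimodes.} Let $W$ be the space of meromorphic sections of $L^k$ with a pole of order at most $\lfloor kb_i\rfloor$ at each $p_i$ and no other poles. By Riemann--Roch, $\dim W\ge km_+-O(1)$.

For $0\ne s\in W$, the Poincar\'e--Lelong formula shows that $\log|s|^2-k\psi'$ is subharmonic outside $S_+$. Its maximum is therefore attained on $S_+$. So on the annuli,
\[
|s|^2\le e^{-(t-6\eps)k}\max_{S_+}|s|^2 .
\]
Let $\chi$ be a cutoff function equal to $0$ on the discs $\{|z|\le r_i/2\}$ and to $1$ outside the $D_i$. The sub-mean value inequality gives $\max_{S_+}|s|^2\le Ck\norm{\chi s}^2$. Hence
\[
\norm{\db(\chi s)}^2\le Ck\,e^{-(t-6\eps)k}\norm{\chi s}^2\qquad\text{for all }s\in W.
\]
The map $s\mapsto\chi s$ is injective, so the min-max principle gives \eqref{lower}.
\end{proof}

\begin{thebibliography}{ILMM}

\bibitem[Be]{Be} R. Berman, \emph{Bergman kernels and local holomorphic Morse inequalities}, Math. Z. 248 (2004), 325--344.

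\bibitem[BB]{BB} R. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010), 337--394.

\bibitem[BV]{BV} J.-M. Bismut and E. Vasserot, \emph{The asymptotics of the Ray--Singer analytic torsion associated with high powers of a positive line bundle}, Comm. Math. Phys. 125 (1989), 355--367.

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem[Ch]{Ch} Y.-L. Chiang, \emph{Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points}, arXiv:2609.24869.

\bibitem[De85]{De85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985), 189--229.

\bibitem[De11]{De11} J.-P. Demailly, \emph{A converse to the Andreotti--Grauert theorem}, Ann. Fac. Sci. Toulouse Math. 20 (2011); arXiv:1011.3635.

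\bibitem[Do]{Do} H. Donnelly, \emph{Spectral theory for tensor products of Hermitian holomorphic line bundles}, Math. Z. 245 (2003), 31--35.

\bibitem[El]{El} D. M. Elton, \emph{Approximate zero modes for the Pauli operator on a region}, J. Spectr. Theory 6 (2016).

\bibitem[Fi]{Fi} S. Finski, \emph{Small eigenvalues of Toeplitz operators, Lebesgue envelopes and Mabuchi geometry}, preprint, 2025.

\bibitem[Ge]{Ge} A. O. Gelfond, \emph{Transcendental and algebraic numbers}, Dover, 1960.

\bibitem[GS]{GS} M. Gromov and M. Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. 1 (1991), 375--404.

\bibitem[HKS]{HKS} B. Helffer, H. Kova\v r\'ik and M. P. Sundqvist, \emph{On the semiclassical analysis of the ground state energy of the Dirichlet Pauli operator III: magnetic fields that change sign}, Lett. Math. Phys. 109 (2019).

\bibitem[HM14]{HM14} C.-Y. Hsiao and G. Marinescu, \emph{Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles}, Comm. Anal. Geom. 22 (2014), 1--108.

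\bibitem[HM]{HM} C.-Y. Hsiao and G. Marinescu, \emph{Berezin--Toeplitz quantization for lower energy forms}, Comm. Partial Differential Equations 42 (2017), 895--942.

\bibitem[ILMM]{ILMM} L. Ioos, W. Lu, X. Ma and G. Marinescu, \emph{Berezin--Toeplitz quantization of non-compact manifolds}, arXiv:2605.19079.

\bibitem[JZ]{JZ} A. Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. 29 (2019), 464--538.

\bibitem[K\"u]{Ku} A. K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. 128 (2006), 1475--1519.

\bibitem[L\"u]{Lu} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994), 455--481.

\bibitem[MM]{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progr. Math. 254, Birkh\"auser, 2007.

\bibitem[Si]{Si} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. 38 (1976), 89--100.

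\bibitem[Sk]{Sk} H. Skoda, \emph{Morphismes surjectifs de fibr\'es vectoriels semi-positifs}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 577--611.

\bibitem[St]{St} B. Sturmfels, \emph{Gr\"obner bases and convex polytopes}, Amer. Math. Soc., 1996.

\end{thebibliography}
\end{document}
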